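# Tree flow sparsifiers of nearly logarithmic quality, by partial deletion and grafting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every undirected capacitated graph on $n$ vertices has a single decomposition tree that predicts the optimal congestion of every multicommodity demand within a factor $O(\log n\,(\log\log n)^2)$. We construct such a tree in deterministic polynomial time. The best previous bound, even for existence, was $O(\log^2 n\log\log n)$, due to Harrelson, Hildrum and Rao (2003). The lower bound is $\Omega(\log n)$. Our result proves a conjecture of Bansal, Jambulapati and Saranurak. Two steps of the construction resemble the partial deletion and grafting techniques that Fleischmann, Li and Li introduced for directed expander decomposition.

## 1. Introduction

Let $G=(V,E,c)$ be a connected undirected capacitated graph on $n$ vertices. A *demand* $M$ assigns a nonnegative amount to each pair of vertices. Let $\mathrm{opt}(M)$ be the least congestion of a fractional routing of $M$ in $G$.

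A *decomposition tree* $T$ is a rooted tree of vertex sets. Its root is $V$, its leaves are the singletons, and the children of a node partition that node. The edge above a node $U$ has capacity $c(\partial U)$, the capacity of the cut $(U,V\setminus U)$. If $M(U)$ is the total demand separated by $U$, then
$$\mathrm{cong}_T(M):=\max_{U\in T,\ U\neq V}\frac{M(U)}{c(\partial U)}\ \le\ \mathrm{opt}(M).$$
The tree is a *tree flow sparsifier of quality $\gamma$* if $\mathrm{opt}(M)\le\gamma\,\mathrm{cong}_T(M)$ for every $M$.

A *tree cut sparsifier* is a weaker object. It only requires that, for each $A\subseteq V$, the minimum cut of $T$ between the leaves in $A$ and the other leaves has capacity at most $\gamma\,c(\partial A)$.

### Previous results

| Source | Type | Quality | Construction |
|---|---|---|---|
| Räcke [R02] | flow | $O(\log^3 n)$ | existence |
| Bienkowski, Korzeniowski, Räcke [BKR03] | flow | $O(\log^4 n)$ | polynomial time |
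| Harrelson, Hildrum, Rao [HHR03] | flow | $O(\log^2 n\log\log n)$ | polynomial time |
| Räcke, Shah [RS14] | cut | $O(\log n\log\log n)$ | existence |
| Räcke, Shah [RS14] | cut | $O(\log^{3/2} n\log\log n)$ | polynomial time |
| [ADK25, HMR25, V26] | cut | $O(\log^2 n\log\log n)$ | near-linear time |
| **This paper** | **flow** | $O(\log n(\log\log n)^2)$ | **polynomial time** |

Grids force quality $\Omega(\log n)$ for both notions [BL97, MMVW97]; see also [HMR25]. Räcke [R08] achieves $O(\log n)$ with a convex combination of many trees. This does not give a single tree, which several applications require (see [ADK25, HMR25]).

Bansal, Jambulapati and Saranurak [BJS26] obtained flow-expander decompositions with overhead $\log^{1+o(1)}n$, and Anand [A26] improved the overhead to $O(\log n\log\log n)$. Those results concern one partition. For the full hierarchy, [BJS26] conjectured that a tree flow sparsifier of quality $\log^{1+o(1)}n$ can be constructed in polynomial time. We prove this.

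**Theorem 1.** There is a deterministic polynomial-time algorithm that, given a connected undirected graph with positive rational capacities written in binary, computes a tree flow sparsifier $T$ of quality
$$\gamma=O\big(\log n\,(\log\log n)^2\big).$$
It also computes an oblivious routing that routes every demand $M$ with congestion at most $\gamma\,\mathrm{cong}_T(M)$.

Thus fewer than $2n$ laminar cuts determine the congestion of all demands within a factor $\gamma$. Even all $2^n$ cuts determine it only within $\Theta(\log n)$ in the worst case [LR99].

The same tree is a cut sparsifier of quality $\gamma$. Indeed, a maximum flow in $T$ between $A$ and $V\setminus A$ is a demand with $\mathrm{cong}_T\le1$, so its value is at most $\gamma\,c(\partial A)$. Theorem 1 therefore also improves the polynomial-time cut bound of [RS14]. It does not improve their existential bound for cuts, and a factor $(\log\log n)^2$ remains above the lower bound.

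### The idea

As in earlier constructions, each cluster routes an all-to-all flow on a vertex weighting that dominates its boundary. Paying the flow–cut gap at each of $\log n$ levels costs $\log^2 n$. We would like an edge to pay only the logarithm of the factor by which its cluster shrinks, because these payments telescope.

Cutting only along sparse cuts does not ensure this. One expander can lie inside many nested clusters and be charged the flow–cut gap by each of them. We need to delete edges that lie in no sparse cut.

Fleischmann, Li and Li [FLL25] must also delete outside sparse cuts, in their non-stop directed cut-matching game. They use two devices:

- **Partial deletion.** A vertex is deleted fractionally, and is removed outright only when its deleted fraction passes a threshold.
- **Grafting.** A maximum flow attaches the mass deleted outside sparse cuts to the mass certified to mix. The minimum cut isolates whatever cannot be attached.

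We borrow these names for two similar steps on edges. In each cluster we compute separators that break it into pieces of relative size $2^{-s}$, for $s=1,2,\dots$. We graft a $1/\mathrm{polylog}(n)$ fraction of their capacity onto the cluster's weighting. We stop at the last scale $t$ at which the graft uses little of that weighting. This choice has two consequences.

1. At scale $t+1$ the graft is large. Hence much of the weighting can be gathered into $2^{t+2}$ groups, and the flow–cut gap is about $t$ rather than $\log n$.
2. At scale $t$ the grafted edges can be partially deleted. Deleted fractions double at each level, so after $O(\log\log n)$ levels these edges are gone. Every edge that paid for $t$ then lies in a cluster smaller by a factor $2^t$.

We use no theorem of [FLL25] as a black box. Several other ingredients have precedents:

- The local search in Lemma 4 follows [R02, BKR03, HHR03].
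- Size-dependent sparsity thresholds, with new cut edges routed back to old weight, come from [HHR03, RS14]; see also [ADK25].
- Doubly exponential mass scales go back to Seymour [S95] and are used in [BJS26, A26].
- Our use of the Mazur map is in the spirit of Matoušek's extrapolation argument [M97].

## 2. Preliminaries

We assume that $G$ is simple, that $n\ge2$, and, after scaling, that capacities are positive integers. Logarithms are base 2.

A *weighting* is a nonnegative function $w$ on vertices. We write $|w|$ for its total and $w|_X$ for its restriction to $X$, extended by zero. For an edge set $F$, let $\deg_F(v)$ be the total capacity of the edges of $F$ at $v$.

A flow is a nonnegative combination of walks, possibly of length zero. Its *congestion* on $e$ is the total amount crossing $e$ in either direction, divided by $c(e)$.

We write $w\to w'$ if there is a flow in which exactly $w(v)$ units start at each vertex $v$ and at most $w'(v)$ units end there. Such flows can be added and scaled. They also compose: $w\to w'$ and $w'\to w''$ give $w\to w''$, with at most the sum of the two congestions on each edge. To see this, continue the flow arriving at $v$ along a scaled-down copy of the flow leaving $v$.

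A *mixing flow* for $w$ sends $w(u)w(v)/|w|$ units from $u$ to $v$ for every ordered pair $(u,v)$. It is empty if $w=0$.

Besides the max-flow min-cut theorem, we use two standard facts. Both algorithms are deterministic and run in polynomial time.

**Fact A (LP duality).** Given a connected graph, a weighting $w\ne0$ and bounds $f(e)>0$, one can find either a mixing flow for $w$ with congestion at most $f(e)$ on each edge $e$, or lengths $\ell\ge0$ whose shortest-path distance $d$ satisfies
$$\sum_{u,v}\frac{w(u)w(v)}{|w|}\,d(u,v)>\sum_e f(e)c(e)\ell(e).$$

**Fact B (Leighton–Rao [LR99], product demands).** There is an integer $\alpha=O(\log n)$, $\alpha\ge2$, with the following property. Given a capacitated graph on a set $W$ of at most $n$ vertices and a weighting $w$, one can find either a mixing flow for $w$ with congestion at most $\alpha$, or a cut $(X,W\setminus X)$ of capacity less than $\frac14\min\{w(X),w(W\setminus X)\}$.

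For nonempty $X\subseteq V$ let $r(X)=\lfloor\log|X|\rfloor$. If $|X|\le2^{-h}|S|$ for an integer $h$, then $r(X)\le r(S)-h$. Fix
$$\Lambda=r(V),\qquad L=\lceil\log(\Lambda+1)\rceil+1,\qquad D=\lceil\log(\alpha\Lambda)\rceil,\qquad \eta=2^{-D},\qquad K=2^{18}.$$
Then $L,D=O(\log\log n)$. Also $\eta\alpha\Lambda\le1$ and $\sum_{j=1}^{\Lambda+1}1/j\le L$.

**Lemma 2 (Mazur map).** Let $p\ge2$ be an integer. For a nonnegative function $g$ on a finite set with positive point masses, put $\Psi(g)=g^p/\|g\|_p^{p-1}$, with $\Psi(0)=0$. Then
$$\|\Psi(g)\|_1=\|g\|_p\qquad\text{and}\qquad\|\Psi(g)-\Psi(g')\|_1\le2p\,\|g-g'\|_p .$$

*Proof.* The identity is immediate, and it gives the inequality when $g$ or $g'$ is zero. Otherwise let $\delta=g'-g$ and $g_\xi=g+\xi\delta$, which is nonzero for $\xi\in[0,1]$. Then
$$\frac{d}{d\xi}\Psi(g_\xi)=p\,\frac{g_\xi^{p-1}\delta}{\|g_\xi\|_p^{p-1}}-(p-1)\,\frac{g_\xi^p}{\|g_\xi\|_p^{p}}\cdot\frac{d}{d\xi}\|g_\xi\|_p .$$
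The first term has $L_1$ norm at most $p\|\delta\|_p$ by Hölder's inequality. The second has $L_1$ norm at most $(p-1)\|\delta\|_p$. Integrate over $\xi$. ∎

## 3. Cutting or certifying one cluster

Let $H$ be a subgraph of $G$ with vertex set $S$. Let $b$ be a strictly positive rational weighting on $S$, and let $J\ge1$ be an integer. In this section, boundaries are taken in $H$. For integers $h\ge1$ define
$$\phi_h=\frac{h}{4L(J+h)},\qquad\text{so that}\qquad \frac1{\phi_h}\le8LJ .$$
A set $X\subseteq S$ is *$h$-sparse* if
$$|X|\le2^{-h}|S|\qquad\text{and}\qquad c(\partial X)<\phi_h\,b(X).$$
Such a set is nonempty. Note that its size is measured by cardinality and its sparsity by $b$.

A *certificate* for $(H,b,J)$ consists of an integer $t\ge0$, a set $Z\subseteq S$ and a set $F\subseteq E(H)$ with three properties.

- **(C1)** Every component of $H-F$ that meets $S\setminus Z$ has at most $2^{-t}|S|$ vertices.
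- **(C2)** $\eta\deg_F\to b$ in $H$ with congestion at most $\kappa:=4L^2J$.
- **(C3)** $b$ has a mixing flow in $H$ whose congestion on each edge $e$ is at most
$$f(e):=K\big(L^2J+Lt\cdot\mathbf 1[e\cap Z=\emptyset]\big).$$

**Proposition 3.** In deterministic polynomial time one can find either an integer $h\ge1$ with an $h$-sparse set, or a certificate.

The rest of this section proves the proposition. If $|S|=1$, take $t=0$ and $Z=F=\emptyset$. If $H$ is disconnected, its smallest component is $1$-sparse. So assume that $H$ is connected and $|S|\ge2$. Put $B=|b|$.

### 3.1 Separators that mix

**Lemma 4.** Let $H'$ be a graph on a set $W$ with $2\le|W|\le n$ and integer capacities $0\le\hat c\le32n^2$. Write $\widehat\deg$ for degrees under $\hat c$. In polynomial time one can find $F_W\subseteq E(H')$ such that:

- every component of $H'-F_W$ has at most $|W|/2$ vertices;
- $\widehat\deg_{F_W}$ has a mixing flow in $H'$ that puts at most $\alpha\hat c(e)$ units on each edge $e$.

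*Proof.* Start with $C=E(H')$, which satisfies the first condition. Apply Fact B to $\widehat\deg_C$. If it returns a flow, output $C$.

Otherwise let $X$ be the side of the returned cut with $|X|\le|W|/2$, and let $C_X$ be the set of edges of $C$ inside $X$. Then
$$4\hat c(\partial X)<\widehat\deg_C(X)\le2\hat c(C_X)+\hat c(\partial X),$$
so $\hat c(\partial X)<\hat c(C_X)$. Replace $C$ by $(C\setminus C_X)\cup\partial X$ and repeat.

Every new component lies inside $X$ or inside an old component, so the first condition is preserved. The integer $\hat c(C)\le32n^4$ strictly decreases in each step. ∎

To apply the lemma, round the capacities of $H$:
$$\tau=\frac{B}{32n^2},\qquad \hat c(e)=\min\{32n^2,\ \lfloor\eta c(e)/\tau\rfloor\}.$$
Edges with $\hat c(e)=0$ remain in the graph. We have $\tau\hat c\le\eta c$. Moreover, for every edge set $C$ and vertex $v$,
$$\tau\,\widehat\deg_C(v)\ \ge\ \min\{B,\ \eta\deg_C(v)\}-\tau n. \tag{1}$$
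Indeed, either some edge of $C$ at $v$ has $\tau\hat c=B$, or each such edge loses less than $\tau$ in the rounding.

Set $C_0=\emptyset$ and perform rounds $s=1,\dots,r(S)$. The *hubs* of round $s$ are the components $W$ of $H-C_{s-1}$ with more than $2^{-s}|S|\ge1$ vertices. Apply Lemma 4 to each hub. Let $C_s$ be $C_{s-1}$ together with the resulting sets $F_W$, and put $y_W=\tau\,\widehat\deg_{F_W}$. The construction has three properties.

- **(H1)** Every component of $H-C_s$ has at most $2^{-s}|S|$ vertices, by induction on $s$.
- **(H2)** Rounds $1,\dots,s$ have fewer than $2^{s+1}$ hubs in total, and their weightings $y_W$ sum to $\tau\,\widehat\deg_{C_s}$. This holds because round $j$ has fewer than $2^j$ hubs and the sets $F_W$ are disjoint.
- **(H3)** All the $y_W$ have mixing flows in $H$ with total congestion at most $1$. The hubs of one round are disjoint, so the total load on $e$ is at most $\Lambda\alpha\tau\hat c(e)\le c(e)$.

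### 3.2 Grafting

For $0\le s\le r(S)$ consider the following single-commodity flow problem in $H$. Vertex $v$ supplies at most $\eta\deg_{C_s}(v)$ and absorbs at most $b(v)$. Edge $e$ has capacity $\kappa c(e)$. Let $m_s$ be the maximum flow value, so $m_0=0$.

**Let $t$ be the largest $s$ with $m_s\le B/16$.** Let $Z\subseteq S$ be the source side of a minimum cut for this problem. Then
$$m_t=\eta\deg_{C_t}(S\setminus Z)+\kappa\,c(\partial Z)+b(Z),$$
and hence
$$b(Z)\le\frac B{16},\qquad c(\partial Z)\le\frac{B}{16\kappa}. \tag{2}$$
Define
$$F=\partial Z\ \cup\ \{e\in C_t:\ e\cap Z=\emptyset\}.$$

A component of $H-F$ that meets $S\setminus Z$ avoids $Z$ and contains no edge of $C_t$. So (C1) follows from (H1).

A maximum flow uses all the supply outside $Z$ and saturates every edge of $\partial Z$ in the direction leaving $Z$. Its restriction to $H[S\setminus Z]$ therefore shows that
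$$(\eta\deg_{C_t}+\kappa\deg_{\partial Z})|_{S\setminus Z}\to b$$
with congestion at most $\kappa$. To route $\eta\deg_F$, first push $\eta c(e)$ units out of $Z$ across each $e\in\partial Z$. Since $2\eta\le\kappa$, the resulting weighting is at most the left side above. This proves (C2).

### 3.3 Mixing

Apply Fact A to $b$ with the bounds $f$ of (C3). If it returns a flow, we have a certificate. Otherwise it returns lengths $\ell$ with distance $d$, and we must find a sparse set.

Let $\pi=b/B$. All expectations below are over independent vertices drawn from $\pi$. Put
$$\nu=\frac1B\sum_e c(e)\ell(e),\qquad \nu'=\frac1B\sum_{e\cap Z=\emptyset}c(e)\ell(e),\qquad \Delta=L^2J\nu+Lt\,\nu'.$$
Then $\nu'\le\nu$, and Fact A says that
$$\mathbb E\,d(u,v)>K\Delta. \tag{3}$$
In particular $\ell\ne0$, so $\Delta>0$.

The *level sets* of a function $\psi\ge0$ on $S$ are the sets $\{v:\psi(v)>\xi\}$ for $\xi\ge0$. If every level set $X$ satisfies $c(\partial X)\ge\beta\,b(X)$, then integrating over $\xi$ gives
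$$\beta B\cdot\mathbb E\,\psi(v)\le\sum_{uv\in E(H)}c(uv)\,|\psi(u)-\psi(v)|. \tag{4}$$

The argument below applies (4) to polynomially many explicit functions. The algorithm tests their level sets, and the complements of those sets, for sparsity. **We assume that none is sparse and contradict (3).**

#### Step 0: distance to a heavy set

Suppose $\pi(A)\ge\theta>0$. A level set $X$ of $d(\cdot,A)$ avoids $A$, so $b(S\setminus X)\ge\theta B\ge\theta\,b(X)$. One of $X$ and $S\setminus X$ has at most $|S|/2$ vertices, and it is not $1$-sparse. Hence $c(\partial X)\ge\phi_1\theta\,b(X)$. By (4),
$$\mathbb E\,d(v,A)\le\frac{8LJ\nu}{\theta}\le\frac{8\Delta}{\theta}. \tag{5}$$
We use (5) for at most two sets $A$.

#### Step 1: few centers suffice

**Claim 5.** There is a set $Q\subseteq S$ with $|Q|\le2^{t+2}$ and $\mathbb E\,d(v,Q)\le2^{10}\Delta$.

*Proof.* If $t=r(S)$, take $Q=S$. Otherwise $m_{t+1}>B/16$. Consider the hubs $W$ of rounds $1,\dots,t+1$ with $y_W\neq0$. For each, choose a vertex $q_W$ minimizing $\sum_v y_W(v)d(v,q_W)$. Let $Q$ be the set of these vertices. By (H2), $|Q|\le2^{t+2}$.

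A minimum is at most an average, and a flow of congestion $1$ has total length at most $B\nu$. So (H3) gives
$$\sum_W\sum_v y_W(v)\,d(v,Q)\le\sum_W\sum_{u,v}\frac{y_W(u)y_W(v)}{|y_W|}\,d(u,v)\le B\nu. \tag{6}$$

Let $w(v)$ be the amount supplied by $v$ in a maximum flow for $s=t+1$. Then $B/16<|w|\le B$ and $w\le\eta\deg_{C_{t+1}}$. Put $\hat w=\min\{w,\sum_Wy_W\}$, pointwise. By (1) and (H2),
$$|\hat w|\ge|w|-\tau n^2\ge B/32 .$$
In particular $Q$ is nonempty.

The part of the maximum flow that starts at $\hat w$ ends at a weighting $b'\le b$ with $|b'|\ge B/32$. Its total length is at most $\kappa B\nu$. By (6) and the triangle inequality,
$$\sum_v b'(v)\,d(v,Q)\le(1+\kappa)B\nu\le5B\Delta .$$
Let $A=\{v:d(v,Q)\le320\Delta\}$. Markov's inequality gives $b'(S\setminus A)\le B/64$, so $\pi(A)\ge1/64$. Now (5) gives $\mathbb E\,d(v,Q)\le320\Delta+512\Delta\le2^{10}\Delta$. ∎

#### Step 2: radii at doubly exponential mass scales

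Put
$$R=2^{16}\Delta,\qquad h_k=2^{k+2},\qquad\theta_k=2^{-2h_k}.$$
Let $z\ge0$ be the least integer with $2h_z\ge t+5$. If $z\ge1$, then $h_z=2h_{z-1}\le t+4$, and $h_z\le t+4$ also holds when $z=0$. Since $t\le\Lambda$, we obtain
$$z\le L,\qquad\sum_{k<z}h_k=h_z-4\le t,\qquad\theta_z|Q|\le\frac18. \tag{7}$$

We define sets $S=A_0\supseteq A_1\supseteq\dots\supseteq A_z$ and radii $\rho_0,\dots,\rho_z$. Given $A_k$, let $\rho_k(v)$ be the smaller of $R$ and
$$\min\big\{\rho\ge0:\ \pi(\{q\in A_k:d(q,v)\le\rho\})\ge\theta_k\big\}.$$
The function $\rho_k$ is $1$-Lipschitz with respect to $d$. For $k<z$ define
$$Y_k(q)=\{v\in S:\ d(q,v)<\rho_k(v)\},\qquad A_{k+1}=\{q\in A_k:\ |Y_k(q)|\le2^{-h_k}|S|\}.$$

For each $v$, the points $q\in A_k$ with $v\in Y_k(q)$ have total mass less than $\theta_k$. Thus $\sum_{q\in A_k}\pi(q)|Y_k(q)|\le\theta_k|S|$. By Markov's inequality, $\pi(A_k\setminus A_{k+1})\le2^{-h_k}$. Since $\sum_k2^{-h_k}<1/8$,
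$$\pi(A_k)\ge7/8\quad\text{for all }k\le z. \tag{8}$$
In particular, all the radii are well defined.

**Claim 6.** For every $k<z$,
$$\mathbb E\Big[\mathbf 1[v\notin Z]\,\big(\rho_k(v)-\rho_{k+1}(v)\big)_+\Big]\le128L(J+h_k)\,\nu'+\frac{R}{4L}.$$

*Proof.* Let $p=4h_k$, so that $\theta_{k+1}=2^{-p}$. Norms are taken on $A_{k+1}$ with the measure $\pi$, which has total mass at most $1$. For each $v\in S$ define a function $g_v$ on $A_{k+1}$ by
$$g_v(q)=\mathbf 1[v\notin Z]\,\big(\rho_k(v)-d(q,v)\big)_+ .$$

Suppose $v\notin Z$ and $\rho_{k+1}(v)<\rho_k(v)$. Then $\rho_{k+1}(v)<R$, so the points of $A_{k+1}$ within distance $\rho_{k+1}(v)$ of $v$ have mass at least $2^{-p}$. On those points, $g_v\ge\rho_k(v)-\rho_{k+1}(v)$. Hence, for every $v$,
$$\mathbf 1[v\notin Z]\,\big(\rho_k(v)-\rho_{k+1}(v)\big)_+\le2\|g_v\|_p. \tag{9}$$

For $q\in A_{k+1}$ let $\psi_q(v)=\Psi(g_v)(q)$. This function of $v$ is supported in $Y_k(q)$, so its level sets have at most $2^{-h_k}|S|$ vertices. They are not $h_k$-sparse, so (4) applies to $\psi_q$ with $\beta=\phi_{h_k}$. Multiply by $\pi(q)$, sum over $q$, and use $\|\Psi(g_v)\|_1=\|g_v\|_p$:
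$$\phi_{h_k}B\cdot\mathbb E\|g_v\|_p\le\sum_{uv\in E(H)}c(uv)\,\|\Psi(g_u)-\Psi(g_v)\|_1 .$$

There are three kinds of edges.

- If $u,v\notin Z$, then $|g_u-g_v|\le2\ell(uv)$ pointwise. By Lemma 2 the norm is at most $4p\,\ell(uv)=16h_k\ell(uv)$.
- If $u\notin Z$ and $v\in Z$, the norm equals $\|g_u\|_p\le R$.
- If $u,v\in Z$, the norm is zero.

Using (2), $h_k/\phi_{h_k}=4L(J+h_k)$, $1/\phi_{h_k}\le8LJ$ and $\kappa=4L^2J$, we get
$$\mathbb E\|g_v\|_p\le\frac{1}{\phi_{h_k}}\Big(16h_k\nu'+\frac{R}{16\kappa}\Big)\le64L(J+h_k)\nu'+\frac R{8L}.$$
Combine this with (9). ∎

Sum Claim 6 over $k<z$ and use (7):
$$\mathbb E\Big[\mathbf 1[v\notin Z]\,\big(\rho_0(v)-\rho_z(v)\big)_+\Big]\le128(L^2J+Lt)\nu'+\frac R4\le128\Delta+\frac R4. \tag{10}$$

#### Step 3: a heavy ball

By Claim 5, Markov's inequality and (8), the vertices of $A_z$ within distance $2^{13}\Delta$ of $Q$ have mass at least $3/4$. Group them by a nearest point of $Q$. Discard the groups of mass less than $\theta_z$, which loses at most $1/8$ by (7). Call a remaining vertex *good* if it lies outside $Z$. By (2), the good vertices have mass at least $1/2$.

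The whole group of a good vertex $v$ lies within distance $2^{14}\Delta=R/4$ of $v$. So $\rho_z(v)\le R/4$. If $\rho_0$ were identically $R$, then (10) would give $\frac38R\le128\Delta+\frac14R$. This means $R\le2^{10}\Delta$, which is false.

So some vertex $v_0$ has $\rho_0(v_0)<R$. The ball of radius $R$ around $v_0$ then has mass at least $\theta_0=2^{-8}$. By (5), $\mathbb E\,d(v,v_0)\le R+2^{11}\Delta$. Therefore
$$\mathbb E\,d(u,v)\le2^{17}\Delta+2^{12}\Delta<K\Delta,$$
contradicting (3). Hence one of the tested sets is sparse.

The tested functions are at most two distance functions and at most $Ln$ functions $\psi_q$. Since $p=O(\log n)$, each value $\psi_q(v)^p$ is a rational number of polynomial bit length. So all level sets can be listed exactly in polynomial time. This proves Proposition 3. ∎

### 3.4 Trimming a sparse set

**Lemma 7.** Given an $h$-sparse set $X_0$, one can find in polynomial time an $h$-sparse set $X\subseteq X_0$ such that
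$$\deg_{\partial X}\to2\phi_h\,b|_X$$
with congestion at most $2$, using only edges of $H$ that meet $X$.

*Proof.* With one minimum cut computation, choose $X\subseteq X_0$ minimizing $c(\partial X)-\phi_hb(X)$. The minimum is negative, so $X$ is $h$-sparse. For $Y\subseteq X$, comparing $X$ with $X\setminus Y$ gives
$$\deg_{\partial X}(Y)\le c(Y,X\setminus Y)+\phi_hb(Y).$$
By max-flow min-cut, $\deg_{\partial X}|_X\to\phi_hb|_X$ in $H[X]$ with congestion at most $1$. Push the weight at the outer endpoints of $\partial X$ across those edges, and then use this flow twice. ∎

## 4. The hierarchy

The algorithm maintains a number $\lambda>0$ and a *deleted fraction* $x(e)\in[0,1]$ for each edge. An edge is *live* if $x(e)<1$ and *dead* otherwise. From now on, $H$ is the graph of live edges, each with its full capacity. The current weighting is
$$b(v)=\lambda+\sum_{e\ni v}x(e)c(e).$$

We build partitions $\mathcal P_0,\mathcal P_1,\dots$ of $V$, each refining the previous one. Write $\lambda_i,H_i,b_i$ for the state at the end of level $i$. Each cluster $S\in\mathcal P_i$ has an integer $J$ and a certificate for $(H_i[S],b_i|_S,J)$.

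**Level 0.** Set $\lambda_0=1/n$, $x=0$ and $\mathcal P_0=\{V\}$. Use $J=1$, $t=0$ and $Z=F=\emptyset$. Condition (C3) holds because $G$ is connected, $|b_0|=1$, and capacities are at least $1$.

**Level $i\ge1$** has two steps.

1. **Partial deletion.** Set $\lambda_i=16\lambda_{i-1}$. Let $F_{i-1}$ be the union of the sets $F$ in the certificates of level $i-1$. Update every edge by
$$x(e)\leftarrow\begin{cases}1&\text{if }c(e)\le\lambda_{i-1}/n,\\ \min\{1,\ 2x(e)+\eta\,\mathbf 1[e\in F_{i-1}]\}&\text{otherwise.}\end{cases}$$
Call the resulting weighting $b_i'$.

2. **Splitting.** For each $P\in\mathcal P_{i-1}$ call $\mathrm{Split}(P)$. For $S\subseteq P$, the call $\mathrm{Split}(S)$ applies Proposition 3 to the current $H[S]$ and $b|_S$, with
$$J(S)=1+r(P)-r(S).$$
   - If it gets a certificate, it adds $S$ to $\mathcal P_i$.
   - Otherwise it trims the sparse set to a set $X$ by Lemma 7. It sets $x(e)=1$ on all edges between $X$ and $S\setminus X$, and calls $\mathrm{Split}(X)$ and $\mathrm{Split}(S\setminus X)$.

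The algorithm stops when all clusters are singletons. The tree $T$ has a node for each cluster of each level, with parents given by inclusion.

A split changes $H$ and $b$ only inside the set being split. So each certificate is still valid at the end of its level. By (C3) and $b_i>0$, every $S\in\mathcal P_i$ is connected in $H_i$.

Dead edges stay dead, and all edges between different clusters are dead. Hence
$$c(\partial_GS)\le b_i(S)\qquad(S\in\mathcal P_i). \tag{11}$$

**Running time.** Once $\lambda_{i-1}\ge n\,c_{\max}$, all edges die and all clusters are singletons. So there are $O(\log(n\,c_{\max}))$ levels, each with fewer than $2n$ calls to Split. Every $x(e)$ is a multiple of $\eta$, and $\lambda_i=16^i/n$. Thus all inputs to Proposition 3 have polynomial bit length, and the algorithm runs in polynomial time.

## 5. Analysis

### 5.1 Routing each level's weight back to the previous level

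**Lemma 8.** For $P\in\mathcal P_{i-1}$ we have $b_i|_P\to2b_i'|_P$. Each split $(X,S\setminus X)$ made inside $P$ at level $i$ contributes congestion at most $4$ to this flow, and only on edges that meet $X$. There is no other congestion.

*Proof.* For nonempty $S\subseteq P$ define
$$a(S)=2-\frac1L\sum_{j=1}^{J(S)}\frac1j\ \in[1,2].$$
This quantity does not increase when $S$ shrinks. If $X$ is $h$-sparse in $S$, then $J(X)\ge J(S)+h$, so
$$a(S)-a(X)\ge\frac{h}{L(J(S)+h)}=4\phi_h. \tag{12}$$

Let $b^S$ be the weighting on $S$ when $\mathrm{Split}(S)$ is called. We show by induction on the recursion that $b_i|_S\to a(S)\,b^S$ with the stated congestion. If $S$ is accepted, then $b_i|_S=b^S$ and no flow needs to move.

Otherwise let $\partial X$ be the set of live edges killed by the split. Then $b^X+b^{S\setminus X}=b^S+\deg_{\partial X}$. The induction hypothesis gives
$$b_i|_S\ \to\ a(X)\,b^S|_X+a(S)\,b^S|_{S\setminus X}+2\deg_{\partial X}.$$
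By Lemma 7, $2\deg_{\partial X}\to4\phi_hb^S|_X$ with congestion at most $4$ on edges meeting $X$. By (12), the resulting weighting is at most $a(S)b^S$. This completes the induction. Finally take $S=P$. ∎

The rule for edges with $c(e)\le\lambda_{i-1}/n$ adds at most $\lambda_{i-1}$ to each vertex weight. So, pointwise,
$$b_i'\le17\lambda_{i-1}+2(b_{i-1}-\lambda_{i-1})+\eta\deg_{F_{i-1}}\le17b_{i-1}+\eta\deg_{F_{i-1}}. \tag{13}$$
For each $P\in\mathcal P_{i-1}$, the grafting flow (C2) of $P$ therefore gives
$$b_i'|_P\to18\,b_{i-1}|_P. \tag{14}$$

We also have
$$|b_i|\le4n\lambda_i. \tag{15}$$
This holds for $i=0$. For the induction step, (C2) implies $|\eta\deg_{F_{i-1}}|\le|b_{i-1}|$. Lemma 8 and (13) then give
$$|b_i|\le2|b_i'|\le2\big(17n\lambda_{i-1}+3|b_{i-1}|\big)\le58n\lambda_{i-1}\le4n\lambda_i .$$

### 5.2 The oblivious routing

Give each node $S\in\mathcal P_i$ the probability distribution $\pi_{i,S}=b_i|_S/b_i(S)$. At a leaf this is a point mass.

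For a cluster $S\in\mathcal P_i$ above the last level, compose three flows:

1. the flow $b_{i+1}|_S\to2b'_{i+1}|_S$ of Lemma 8;
2. twice the flow (14), which gives $2b'_{i+1}|_S\to36\,b_i|_S$;
3. $36$ times the mixing flow (C3) of $S$.

In the composed flow, each $u\in S$ sends $b_{i+1}(u)$ units, and their endpoints are distributed according to $\pi_{i,S}$. Shorten all walks to simple paths. Let $\Phi_i$ be the sum of these flows over $S\in\mathcal P_i$.

Let $U\in\mathcal P_{i+1}$ be a child of $S$. Take the part of $\Phi_i$ that starts in $U$ and divide it by $b_{i+1}(U)$. This is a unit flow $\Phi^U$ from $\pi_{i+1,U}$ to $\pi_{i,S}$.

To route one unit from $u$ to $v$, follow the path between their leaves in $T$. Use $\Phi^U$ when going up from a node $U$, and its reverse when going down to $U$. These flows concatenate to a unit flow from $u$ to $v$, which does not depend on the demand.

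A demand $M$ uses $\Phi^U$ in total amount $M(U)$. By (11),
$$M(U)\le\mathrm{cong}_T(M)\,c(\partial_GU)\le\mathrm{cong}_T(M)\,b_{i+1}(U).$$
So $M$ is routed with congestion at most $\mathrm{cong}_T(M)$ times the congestion of $\sum_i\Phi_i$.

### 5.3 The congestion telescopes

**Lemma 9.** The flow $\sum_i\Phi_i$ has congestion $O\big(L(L+D)\log n\big)$.

*Proof.* Fix an edge $e=uv$.

*Early levels.* The flow $\Phi_i$ uses simple paths, and by (15) its value is $|b_{i+1}|\le64n\lambda_i$. The numbers $\lambda_i$ grow geometrically. So the levels with $\lambda_i<c(e)/n$ contribute $O(1)$ congestion to $e$ in total.

For the other levels we bound the three constituent flows separately.

*Splitting flows.* Each time a vertex lies on the sparse side $X$ of a split, its current set at least halves. This happens at most $\Lambda$ times during the whole algorithm. By Lemma 8, the flows of type 1 contribute at most $8\Lambda$ to $e$ in total.

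*Grafting and mixing flows.* At level $i$, the flows of types 2 and 3 use only edges of $H_i$. If $e\in H_i$, then $\lambda_i<16n\,c(e)$ by the first case of the deletion rule. So it suffices to consider the set $I$ of levels with
$$c(e)/n\le\lambda_i<16n\,c(e),$$
and $|I|=O(\log n)$.

Let $S_i$ be the level-$i$ cluster containing $u$, with parameters $J_i,t_i,Z_i$. Put $S_i=\{u\}$ beyond the last level. By (C2) and (C3), the flows of types 2 and 3 at level $i$ contribute at most
$$8L^2J_i+36K\big(L^2J_i+L\,t_i\,\mathbf 1[u\notin Z_i]\big). \tag{16}$$

We have $J_0=1$ and $J_i=1+r(S_{i-1})-r(S_i)$ for $i\ge1$. Hence
$$\sum_{i\in I}J_i\le|I|+\Lambda=O(\log n). \tag{17}$$

Now suppose $u\notin Z_i$. Every edge of $F_i$ has deleted fraction at least $\eta=2^{-D}$ at level $i+1$. The fraction at least doubles at each later level until it reaches $1$, so the edge is dead by level $i+D+1$.

The cluster $S_{i+D+1}\subseteq S_i$ is connected by edges that are live at its own level. It therefore lies inside the component of $u$ in $H_i[S_i]-F_i$. By (C1), $|S_{i+D+1}|\le2^{-t_i}|S_i|$. So, for every level $i$,
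$$t_i\,\mathbf 1[u\notin Z_i]\le r(S_i)-r(S_{i+D+1}).$$
The right side telescopes within each residue class modulo $D+1$, giving
$$\sum_i t_i\,\mathbf 1[u\notin Z_i]\le(D+1)\Lambda. \tag{18}$$

Summing (16) over $I$ and using (17) and (18) gives $O(L^2\log n+LD\log n)$. ∎

**Proof of Theorem 1.** Section 4 constructs $T$ in deterministic polynomial time. By Section 5.2 and Lemma 9, its quality is
$$O\big(L(L+D)\log n\big)=O\big(\log n\,(\log\log n)^2\big).$$

To compute the oblivious routing, solve one linear program. For each non-root node $U$ it asks for a unit flow from the distribution of $U$ to that of its parent. It minimizes the total congestion when these flows are scaled by $c(\partial_GU)$. The flows $\Phi^U$ are a feasible solution that meets the bound above.

Finally, merge consecutive tree nodes that are equal as sets. This leaves $\mathrm{cong}_T$ unchanged and gives a tree with fewer than $2n$ nodes. ∎

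## References

- **[A26]** A. Anand. Greedy region growing: improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237.
- **[ADK25]** D. Agassy, D. Dorfman, H. Kaplan. Improved tree sparsifiers in near-linear time. arXiv:2511.06574.
- **[BJS26]** N. Bansal, A. Jambulapati, T. Saranurak. Expander decomposition with almost optimal overhead. ICALP 2026; arXiv:2602.15015.
- **[BKR03]** M. Bienkowski, M. Korzeniowski, H. Räcke. A practical algorithm for constructing oblivious routing schemes. SPAA 2003.
- **[BL97]** Y. Bartal, S. Leonardi. On-line routing in all-optical networks. ICALP 1997.
- **[FLL25]** H. Fleischmann, G. Z. Li, J. Li. Improved directed expander decompositions. arXiv, July 2025.
- **[HHR03]** C. Harrelson, K. Hildrum, S. Rao. A polynomial-time tree decomposition to minimize congestion. SPAA 2003.
- **[HMR25]** M. Henzinger, R. Münk, H. Räcke. An improved quality hierarchical congestion approximator in near-linear time. arXiv:2511.03716.
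- **[LR99]** T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46, 1999.
- **[M97]** J. Matoušek. On embedding expanders into $\ell_p$ spaces. Israel J. Math. 102, 1997.
- **[MMVW97]** B. Maggs, F. Meyer auf der Heide, B. Vöcking, M. Westermann. Exploiting locality for data management in systems of limited bandwidth. FOCS 1997.
- **[R02]** H. Räcke. Minimizing congestion in general networks. FOCS 2002.
- **[R08]** H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- **[RS14]** H. Räcke, C. Shah. Improved guarantees for tree cut sparsifiers. ESA 2014.
- **[S95]** P. D. Seymour. Packing directed circuits fractionally. Combinatorica 15, 1995.
- **[V26]** T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.
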